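\documentclass[preprint,10pt,a4paper]{elsarticle}
\usepackage{amsmath,amssymb,amsthm,dsfont}
\usepackage[T1]{fontenc}
\journal{ }

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\tr}{{\rm Tr}\,}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\PP{{\mathbb P}}
\newcommand\EE{{\mathbb E}}
\newcommand\E{{\mathcal E}}
\newcommand\K{{\mathcal K}}
\newcommand\N{{\mathcal N}}
\renewcommand\S{{\mathcal S}}
\newcommand\1{{\mathds{1}}}
\newcommand{\norm}[1]{\left\| #1\right\|}
\newcommand{\pscal}[1]{\left\langle #1\right\rangle}

\begin{document}

\begin{frontmatter}
\title{The Coulomb gap in disordered crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

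\begin{abstract}
In this article, we prove that Coulomb forces deplete the density of localized states at the Fermi level of a disordered crystal, as predicted by Efros and Shklovskii in 1975. The electrons live on $\Z^d$, $d\in\{2,3\}$, and all estimates are uniform in the size of the sample. For the classical Coulomb glass with random nuclear charges and regular random on-site energies, we show that the number of states per unit volume within $\epsilon$ of the Fermi level is $O(\epsilon^d)$, which is the Efros-Shklovskii bound. Up to a power of $|\log\epsilon|$, this remains true for arbitrary bounded on-site energies, for compact many-electron excitations, and for the localized orbitals of the Hartree-Fock model. When only the on-site energies are random, we prove that the gap exists, with a weaker rate.
\end{abstract}
\end{frontmatter}

\tableofcontents

\section{Introduction}

The electrical properties of a solid at low temperature are governed by its electronic states near the Fermi level. In a strongly disordered material, such as a lightly doped semiconductor, these states are localized. The electrons are then too immobile to screen one another as they do in a metal, and the long range of the Coulomb force has visible consequences.

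\medskip

Without interactions, the density of states of a random system has no reason to be special at the Fermi level. The number $\N(\epsilon)$ of states per unit volume at distance at most $\epsilon$ from this level is typically of order $\epsilon$~\cite{Wegner}. Pollak~\cite{Pollak} and Srinivasan~\cite{Srinivasan} realized that Coulomb forces should reduce this number. Efros and Shklovskii~\cite{ES} then argued that, in dimension $d\in\{2,3\}$,
\begin{equation}\label{eq:ES}
\N(\epsilon)\leq C\epsilon^d .
\end{equation}
In other words, the density of states should vanish at least like $\epsilon^{d-1}$. This \emph{Coulomb gap} underlies their law for the hopping conductivity, and it has been seen in tunneling experiments~\cite{MasseyLee}. The bound is thought to be saturated for $d=2$, while for $d=3$ a still stronger depletion is expected at very low energy~\cite{Efros,EfrosSkinner}. Simulations display a gap, with apparent exponents which have been much debated~\cite{DLR,Mobius}. A gap is also found numerically in Hartree-Fock theory~\cite{YangMacDonald,Epperlein}.

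The argument for~\eqref{eq:ES} is short. Let $i$ be an occupied site and $j$ an empty site of a ground state, with energies $E_i\leq0\leq E_j$ measured from the Fermi level. Moving the electron from $i$ to $j$ cannot lower the energy, hence
\begin{equation}\label{eq:pair}
E_j-E_i\geq |i-j|^{-1}.
\end{equation}
Occupied and empty states of energy at most $\epsilon$ are thus at distance at least $1/(2\epsilon)$ from each other. \emph{If} both kinds are equally numerous and are spread homogeneously, then~\eqref{eq:ES} follows. But~\eqref{eq:pair} says nothing about two states of the same kind, which could gather in large clusters. We refer to~\cite{MullerWyart} for a review of such stability arguments. The difficulty is real: Example~\ref{ex:nogap} below is a true ground state with no Coulomb gap.

On the mathematical side, Blanc, Le Bris and Lions~\cite{BLBL} have treated Thomas-Fermi type theories with random nuclei. Canc\`es, Lahbabi and Lewin~\cite{CLL} have constructed reduced Hartree-Fock ground states of disordered crystals. For short-range forces, localization in Hartree-Fock type models was obtained by Ducatez~\cite{Ducatez} and by Matos and Schenker~\cite{MatosSchenker}, who also prove H\"older continuity of the integrated density of states. The Hartree-Fock analogue of~\eqref{eq:pair} is due to Bach, Lieb, Loss and Solovej~\cite{BLLS}. None of these works gives a depletion at the Fermi level in the thermodynamic limit. To our knowledge, even $\N(\epsilon)=o(\epsilon)$ has not been proved for a disordered ground state with Coulomb forces.

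\medskip

The purpose of this article is to prove~\eqref{eq:ES}. We take our point of view from~\cite{CLL}, where the Coulomb gap is not discussed. There, the disorder is a stationary random \emph{nuclear charge} $\mu$, which enters the energy only through a quadratic form in the total charge $\rho-\mu$. All quantities are counted per unit volume, and finite samples are turned into stationary states by averaging over translations. A uniform bound on the potential is singled out as the key to Coulomb forces. On a lattice such a bound is available, and it can be combined with the randomness of $\mu$ in the following way.

A region of size $s$ has a capacitance of order $s$. By changing slightly the nuclear charges that it contains, one can shift its potential by an amount of order one, at a bounded cost in probability. During this shift, the bound on the potential allows only $O(s)$ electrons to enter or leave. Each of them spends a fraction $O(\epsilon)$ of the time near the Fermi level. The region therefore contains a low-energy state with probability $O(\epsilon s)$. Our main estimate is that this can be done in several regions at once. Loosely speaking,
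\begin{equation}\label{eq:loose}
\PP\big(\text{$k$ distant cubes of side $s$ all contain a low-energy state}\big)\leq C_k(\epsilon s)^k,
\end{equation}
although the cubes are by no means independent. This rules out clusters. We never use~\eqref{eq:pair}.

\medskip

In Section~\ref{sec:states} we introduce the Hartree-Fock model on a lattice, which contains the classical Coulomb glass as a special case. The bound on the potential is proved in Section~\ref{sec:screening}. Section~\ref{sec:gap} contains our main results, for i.i.d.\ nuclear charges whose fluctuations may be arbitrarily weak. Theorem~\ref{thm:log} states that
$$\N(\epsilon)\leq C\epsilon^d|\log\epsilon|^A$$
for the Coulomb glass with any bounded on-site energies, and gives the same bound for localized Hartree-Fock orbitals. Theorem~\ref{thm:sharp} gives exactly~\eqref{eq:ES} when the on-site energies are also i.i.d., with a regular density. In Section~\ref{sec:onsite} we turn to the model of~\cite{Efros}, in which the background is not random. For a regular density of on-site energies, we obtain $\N(\epsilon)\leq C\epsilon^{8/7}$ if $d=3$ and $\N(\epsilon)\leq C\epsilon|\log\epsilon|^{-1/2}$ if $d=2$. Finally, Section~\ref{sec:thermo} transfers the classical results to stationary ground states of the infinite crystal.

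Several of our tools have ancestors. Bounding an averaged response by shifting the disorder goes back to Aizenman and Wehr~\cite{AW}. The pigeonhole argument behind~\eqref{eq:loose} is in the spirit of the isolation lemma~\cite{MVV}, and~\eqref{eq:loose} plays the role of Minami's estimate~\cite{Minami}. Maximum principles for Coulomb systems are used in~\cite{BLBL,Thoma}, and charge fluctuations are deduced from bounds on the potential in~\cite{CohenHernandez}.

Let us close this introduction with what is not proved. We give no lower bound on $\N(\epsilon)$, and our constants depend on the law of the disorder. The exponent $d$ remains open when the nuclear charges are deterministic or take finitely many values.

\section{Electronic states on a disordered lattice}\label{sec:states}

\subsection{The Hartree-Fock model}

Throughout the article $d\in\{2,3\}$, and $\Z^d$ is seen as a subset of $\R^3$, with $\Z^2$ in the horizontal plane. A \emph{cube of side $s$} is a translate in $\Z^d$ of $\{1,\dots,s\}^d$. The sample is $\Lambda=\{1,\dots,L\}^d$, and $(\delta_j)$ is the canonical basis of $\ell^2(\Lambda)$. The Coulomb kernel is $v(j)=1/|j|$ for $j\neq0$, with $v(0)=0$.

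We fix $0<a<1/2$ and $W>0$. The nuclear charges are numbers $\mu_j\in[a,1-a]$. The one-body Hamiltonian is a self-adjoint operator $h$ on $\ell^2(\Lambda)$ with $\norm{h}\leq W$. It contains the hopping terms, the on-site energies and the chemical potential, so that the Fermi level is $0$. Constants never depend on $L$, $h$, $\epsilon$, or the radius $\xi$ introduced below.

The electrons are spinless. Their state is a density matrix in the set $\K$ of the self-adjoint operators on $\ell^2(\Lambda)$ such that $0\leq\gamma\leq1$. Its density is $\rho_\gamma(j)=\gamma_{jj}$ and its energy is
\begin{equation}\label{eq:energy}
\boxed{\E_\mu(\gamma)=\tr(h\gamma)+\frac12\sum_{i,j\in\Lambda}v(i-j)\Big((\rho_\gamma(i)-\mu_i)(\rho_\gamma(j)-\mu_j)-|\gamma_{ij}|^2\Big).}
\end{equation}
The potential and the mean-field operator of $\gamma$ are
$$U_i=\sum_{j\in\Lambda}v(i-j)(\rho_\gamma(j)-\mu_j),\qquad H_{ij}=h_{ij}+U_i\1_{i=j}-v(i-j)\gamma_{ij}.$$
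A \emph{ground state} is an orthogonal projection which minimizes $\E_\mu$ on $\K$. The following facts are standard~\cite{Lieb,BLLS}.

\begin{lemma}[Ground states]\label{lem:GS}
Ground states exist, and each of them satisfies
\begin{equation}\label{eq:SCF}
\1_{(-\infty,0)}(H)\leq\gamma\leq\1_{(-\infty,0]}(H).
\end{equation}
Moreover, for all $u\in\ell^2(\Lambda)$ and $t\in\R$,
\begin{equation}\label{eq:Koopmans}
\E_\mu\big(\gamma+t|u\rangle\langle u|\big)=\E_\mu(\gamma)+t\pscal{u,Hu}.
\end{equation}
\end{lemma}

\begin{proof}
For any self-adjoint $\gamma$ and $\kappa$, we have
$$\E_\mu(\gamma+\kappa)=\E_\mu(\gamma)+\tr(H\kappa)+\frac12\sum_{i,j}v(i-j)\big(\kappa_{ii}\kappa_{jj}-|\kappa_{ij}|^2\big).$$
The last sum vanishes if $\kappa$ has rank one, which gives~\eqref{eq:Koopmans}. The eigenvalues of a minimizer can therefore be moved to $0$ or $1$, one after the other, without increasing the energy. A minimizer also minimizes $\gamma'\mapsto\tr(H\gamma')$ on the convex set $\K$, and this is~\eqref{eq:SCF}.
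\end{proof}

By~\eqref{eq:SCF}, $\gamma$ and $H$ commute. A normalized common eigenvector $u$ is called an \emph{orbital}. Its \emph{energy} is $\pscal{u,Hu}$ and its \emph{radius} is $\min_{c\in\Lambda}\sum_j|j-c|\,|u_j|^2$.

\subsection{The classical Coulomb glass}

Assume that there is no hopping, that is, $h={\rm diag}(w)$. For $n\in\{0,1\}^\Lambda$, the state $\gamma={\rm diag}(n)$ has the energy
$$\sum_jw_jn_j+\frac12\sum_{i\neq j}\frac{(n_i-\mu_i)(n_j-\mu_j)}{|i-j|}.$$
This is the \emph{Coulomb glass}. The energy of any projection is an average of these numbers, with the weights given by the corresponding Slater determinant. Minimizing configurations $n$ are thus ground states in the above sense. Their mean-field operator is diagonal, with the \emph{site energies}
$$E_j=w_j+U_j$$
as entries. Changing the occupation of the sites of a set $B$ changes the energy by
\begin{equation}\label{eq:flip}
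\sum_{j\in B}\sigma_jE_j+\frac12\sum_{i,j\in B}\sigma_i\sigma_j\,v(i-j),\qquad \sigma_j=1-2n_j .
\end{equation}
When $\mu$ or $w$ is random, we set
\begin{equation}\label{eq:defN}
\boxed{\N_L(\epsilon)=\frac1{L^d}\,\EE\Big(\max_n\#\{j\in\Lambda\;|\;|E_j|\leq\epsilon\}\Big),}
\end{equation}
where the maximum is over the minimizing configurations. If $w$ has a density, there is almost surely only one.

\begin{example}[A ground state without a gap]\label{ex:nogap}
Let $L$ be even, $\mu_j=1/2$, and let $n$ be a checkerboard configuration. The potential of a block of side $2$ decays like $|x|^{-d-1}$, so $U$ is bounded uniformly in $L$. Choose $w$ so that $E_j=3$ on the empty sites, while on the occupied sites the $E_j$ are independent and uniform in $[-1,0]$. By Baxter's inequality~\cite[Theorem 5.4]{LS}, the second sum in~\eqref{eq:flip} is at least $-3$ times the number of added electrons. Hence $n$ is a ground state, and $\N_L(\epsilon)=\epsilon/2$ for $\epsilon\leq1$. Stability under all rearrangements does not imply~\eqref{eq:ES}, even when the $w_j$ are independent.
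\end{example}

\subsection{Charged excitations}

The next notion covers site energies, localized orbitals, and the addition or removal of one electron accompanied by a nearby rearrangement of the others.

\begin{definition}[Soft sites]\label{def:soft}
Let $\gamma$ be a ground state, $\epsilon>0$, $\xi\geq1$ and $\sigma=\pm1$. We denote by $\S^\sigma_{\epsilon,\xi}(\gamma)$ the set of the sites $c\in\Lambda$ for which there exists $\widetilde\gamma\in\K$ with
$$\E_\mu(\widetilde\gamma)\leq\E_\mu(\gamma)+\epsilon,\qquad \tr(\widetilde\gamma-\gamma)=\sigma,\qquad \sum_j|j-c|\,|\rho_{\widetilde\gamma}(j)-\rho_\gamma(j)|\leq\xi .$$
The union of these two sets is $\S_{\epsilon,\xi}(\gamma)$.
\end{definition}

\begin{lemma}[Localized orbitals give soft sites]\label{lem:orbitals}
An orthonormal family of orbitals of $\gamma$, with energies in $[-\epsilon,\epsilon]$ and radii at most $\xi$, has at most $2\,\#\S_{\epsilon,3\xi}(\gamma)$ elements. In the Coulomb glass, every site with $|E_j|\leq\epsilon$ belongs to $\S_{\epsilon,1}(\gamma)$.
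\end{lemma}

\begin{proof}
Let $u$ be such an orbital, with center $c$. We can remove it if it is filled, or add it if it is empty. By~\eqref{eq:Koopmans}, this costs at most $\epsilon$. All the sites within distance $2\xi$ of $c$ are thus in $\S_{\epsilon,3\xi}(\gamma)$, and they carry at least half of the mass of $u$. We conclude by summing over $u$, since $\sum_u|u_j|^2\leq1$ for every $j$. For the last statement, take $u=\delta_j$.
\end{proof}

By compactness, the maxima over ground states which appear below are upper semi-continuous functions of $(h,\mu)$. In particular they are measurable.

\section{Screening of the Coulomb potential}\label{sec:screening}

It is convenient to extend $U$ to the whole space. Let $\chi=(6/\pi)\1_{B(0,1/2)}$ be the uniform probability density on a ball of $\R^3$, and let $V$ be the solution vanishing at infinity of
\begin{equation}\label{eq:Poisson}
-\Delta V=4\pi\sum_{j\in\Lambda}(\rho_\gamma(j)-\mu_j)\,\chi(\cdot-j).
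\end{equation}
The balls are disjoint, hence $|\Delta V|\leq24$. By Newton's theorem,
\begin{equation}\label{eq:VU}
V(j)=U_j+3(\rho_\gamma(j)-\mu_j),\qquad j\in\Lambda.
\end{equation}

\begin{proposition}[Uniform bound on the potential]\label{prop:screening}
For every $\mu\in[a,1-a]^\Lambda$ and every ground state,
$$\sup_{\R^3}|V|+\max_\Lambda|U|\leq C(a,W).$$
\end{proposition}

\begin{proof}
Assume that $M=\sup V>0$. The function $V$ tends to zero at infinity, and it is subharmonic outside the closed balls around the sites where $\rho_\gamma(j)>\mu_j$. Hence $M=V(x_0)$, with $|x_0-j|\leq1/2$ for one of these sites $j$.

The function $f=M-V$ is non-negative. Since $|\Delta f|\leq24$, its average on a ball of radius $r$ differs from its value at the center by at most $24r^2/10$. As $f(x_0)=0$ and $B(j,1/2)\subset B(x_0,1)$, we get $f(j)\leq8\times2.4+0.6<20$. By~\eqref{eq:VU}, $M\leq U_j+23$.

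Next, we have
$$\norm{(H-U_j)\delta_j}\leq W+\Big(\sum_i v(i-j)^2|\gamma_{ij}|^2\Big)^{1/2}\leq W+1 .$$
The operator $H$ commutes with $\gamma$ and is non-positive on its range. If $U_j>0$, it follows that
$$U_j\norm{\gamma\delta_j}\leq\norm{(H-U_j)\gamma\delta_j}\leq W+1 .$$
Since $\norm{\gamma\delta_j}^2=\rho_\gamma(j)>a$, we find $M\leq(W+1)a^{-1/2}+23$. The infimum of $V$ is estimated in the same way, with $1-\gamma$ and $1-\mu$ in place of $\gamma$ and $\mu$.
\end{proof}

\section{The Coulomb gap for random nuclear charges}\label{sec:gap}

\subsection{Statement of the results}

In this section we make the following assumption.

\medskip\noindent
\textbf{(A)} \emph{The $\mu_j$ are i.i.d.\ with values in $[a,1-a]$. Their law is bounded from below by a positive multiple of the Lebesgue measure on some interval.}
\medskip

For instance, the $\mu_j$ can be uniform on an arbitrarily small interval. The operator $h$ is deterministic, or random and independent of $\mu$.

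\begin{theorem}[Coulomb gap for localized excitations]\label{thm:log}
Assume {\rm(A)}. There exist constants $C$ and $A$, depending only on $d$, $a$, $W$ and the law of $\mu_j$, such that for all $0<\epsilon\leq1/4$, $\xi\geq1$ and $L\geq1/\epsilon$,
\begin{equation}\label{eq:main}
\frac1{L^d}\,\EE\Big(\max_\gamma\#\S_{\epsilon,\xi}(\gamma)\Big)\leq C\,(\xi\epsilon)^d\,|\log\epsilon|^A,
\end{equation}
where the maximum is over all ground states. The same bound holds for the size of any orthonormal family of orbitals with energies in $[-\epsilon,\epsilon]$ and radii at most $\xi$. For the Coulomb glass,
$$\N_L(\epsilon)\leq C\epsilon^d|\log\epsilon|^A .$$
\end{theorem}

Localization is not assumed here. For the Hartree-Fock model, the theorem says that if the density of states stays positive at the Fermi level, then most orbitals within $\epsilon$ of this level have a radius of at least $\epsilon^{-1+1/d}$, up to logarithms.

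The logarithm can be removed for the Coulomb glass when the on-site energies have a regular law. Given a continuous probability density $p$, we call a number $x$ \emph{$\eta$-regular} if $p(x+u)\geq p(x)/2$ for all $|u|\leq\eta$.

\medskip\noindent
\textbf{(B)} \emph{The $w_j$ are i.i.d., independent of $\mu$, with a continuous density $p$ supported in $[-W,W]$. There are $b>d$ and $C$ such that $\PP(w_j\text{ is not $\eta$-regular})\leq C\eta^b$ for all $0<\eta\leq1$.}
\medskip

An example is $p(x)=c\,(W^2-x^2)_+^3$, with $b=4$.

\begin{theorem}[Efros-Shklovskii bound]\label{thm:sharp}
For the Coulomb glass under the assumptions {\rm(A)} and {\rm(B)}, there is a constant $C$ such that
$$\N_L(\epsilon)\leq C\epsilon^d$$
for all $0<\epsilon\leq1/4$ and $L\geq1/\epsilon$.
\end{theorem}

We first establish~\eqref{eq:loose} in Proposition~\ref{prop:k}. We then use it on a sequence of scales to count soft sites in Proposition~\ref{prop:count}, which yields Theorem~\ref{thm:log}. Theorem~\ref{thm:sharp} follows by comparing different values of $\epsilon$. Until Section~\ref{sec:sharp}, we condition on $h$.

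\subsection{Simultaneous excitations in distant cubes}

\begin{proposition}[Estimate for $k$ cubes]\label{prop:k}
Assume {\rm(A)} and let $k\geq1$. There exist an integer $D$ and constants $C_1,C$ with the following property. Let $0<\epsilon\leq1/4$, $\xi\geq1$, $\sigma=\pm1$, and let $s$ be an integer with
$$C_1\xi|\log\epsilon|\leq s\leq1/\epsilon .$$
Let $Q_1,\dots,Q_k\subset\Lambda$ be cubes of side $s$, at mutual distances at least $Ds$. Let $Z$ be the set of the $\mu\in[a,1-a]^\Lambda$ having a ground state $\gamma$ such that $\S^\sigma_{\epsilon,\xi}(\gamma)$ meets each of these cubes. Then
$$\PP(\mu\in Z)\leq C(\epsilon s)^k .$$
\end{proposition}

The set $Z$ is closed. We shall estimate its size on $k$-dimensional slices, and then apply the following lemma, which is proved in the Appendix.

\begin{lemma}[From slices to probabilities]\label{lem:slices}
Let $F$ be the disjoint union of finite sets $F_1,\dots,F_k$, and let $f_\alpha\in\R^F$ be supported in $F_\alpha$, with $\norm{f_\alpha}_2\leq1$. Let $y\in\R^F$ have i.i.d.\ coordinates with density $\psi^2$, where $\psi\in C_c^\infty(\R,\R)$. Assume that a Borel set $Z\subset\R^F$ satisfies
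$$\Big|\Big\{t\in[0,1]^k\;\Big|\;z+\sum_\alpha t_\alpha f_\alpha\in Z\Big\}\Big|\leq\eta\qquad\text{for all } z\in\R^F .$$
Then $\PP(y\in Z)\leq(1+2\norm{\psi'}_{L^2})^k\,\eta$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:k}]
We proceed in five steps.

\paragraph{Step 1} \textit{Choice of the charges to be varied.}
By (A), the law of $\mu_j$ can be written as $\theta\psi^2dx+(1-\theta)\nu$, where $0<\theta<1$, $\psi^2$ is a probability density with $\psi\in C_c^\infty$, and $\nu$ is a probability measure. We generate $\mu$ by first declaring each site \emph{free} with probability $\theta$, independently. We then draw $\mu_j$ from $\psi^2dx$ on the free sites and from $\nu$ on the others.

Let $F_\alpha$ be the set of the free sites of $Q_\alpha$. By Chernoff's bound, we have
\begin{equation}\label{eq:free}
\#F_\alpha\geq\theta s^d/2\qquad\text{for all }\alpha,
\end{equation}
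except with probability $ke^{-\theta s^d/8}$. For $C_1$ large, this is at most $k\epsilon^k$, and $\theta s^d\geq4$. We now condition on the sets $F_\alpha$, assumed to satisfy~\eqref{eq:free}, and on the charges outside their union.

\paragraph{Step 2} \textit{The potentials of these charges.}
Let
$$f_\alpha=s^{1-d}\1_{F_\alpha},\qquad g_\alpha(i)=\sum_jv(i-j)f_\alpha(j),\quad i\in\Z^d .$$
Then $\norm{f_\alpha}_1\leq s$ and $\norm{f_\alpha}_2^2\leq s^{2-d}\leq1$. With $c_0=\theta/8$ and an absolute constant $C_0$, we have
\begin{equation}\label{eq:gates}
0\leq g_\alpha\leq C_0,\qquad g_\alpha\geq c_0\ \text{ on }Q_\alpha,\qquad g_\alpha\leq1/D\ \text{ on }Q_\beta\ \text{ for }\beta\neq\alpha .
\end{equation}
The lower bound comes from $g_\alpha\geq s^{1-d}(\#F_\alpha-1)/(\sqrt3\,s)$ on $Q_\alpha$.

For neighboring sites $i,i'$ we have $|v(i-j)-v(i'-j)|\leq C(1+|i-j|)^{-2}$. The sum of this bound over $j\in Q_\alpha$ is $O(s)$ if $d=3$ and $O(\log s)$ if $d=2$. Increasing $C_0$, we obtain
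\begin{equation}\label{eq:Lip}
|g_\alpha(i)-g_\alpha(i')|\leq C_0\frac{\log s}{s}\,|i-i'|\qquad\text{for all }i,i'\in\Z^d .
\end{equation}
We take $D\geq4k/c_0$ and $C_1\geq4kC_0/c_0$. As $\log s\leq|\log\epsilon|$, this ensures that
\begin{equation}\label{eq:choice}
\frac kD+kC_0\,\xi\,\frac{\log s}s\leq\frac{c_0}2 .
\end{equation}

Fix any $z\in\R^\Lambda$. For $t\in[0,1]^k$ and $\gamma\in\K$, we set
$$\mu^t=z+\sum_\alpha t_\alpha f_\alpha,\qquad X(\gamma)=\big(\pscal{g_\alpha,\rho_\gamma}\big)_{1\leq\alpha\leq k}\in\R^k .$$
Expanding~\eqref{eq:energy}, we see that
\begin{equation}\label{eq:affine}
\E_{\mu^t}(\gamma)=\E_z(\gamma)-t\cdot X(\gamma)+c(t),
\end{equation}
where $c(t)$ does not depend on $\gamma$. Let $T=\{t\in[0,1]^k\;|\;\mu^t\in Z\}$. For each $t\in T$, we pick a ground state $\gamma_t$ as in the definition of $Z$.

\paragraph{Step 3} \textit{For $t\in T$, the vector $X(\gamma_t)$ lies in a fixed cube of side $Cs$.}
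Let $U$ be the potential of $\gamma_t$ with the nuclear charges $\mu^t$. Then
$$\pscal{g_\alpha,\rho_{\gamma_t}}-\pscal{g_\alpha,z}=\pscal{f_\alpha,U}+\sum_\beta t_\beta\pscal{g_\alpha,f_\beta}.$$
Since $\mu^t\in[a,1-a]^\Lambda$, Proposition~\ref{prop:screening} applies. The right side is thus bounded in absolute value by $(C(a,W)+kC_0)\,s$.

\paragraph{Step 4} \textit{If $t,t'\in T$ and $|X(\gamma_t)-X(\gamma_{t'})|_1\leq c_0/4$, then $|t-t'|_\infty\leq4\epsilon/c_0$.}
Let $\tau=t'-t$ and choose $\alpha$ with $|\tau_\alpha|=|\tau|_\infty$. Exchanging $t$ and $t'$ if necessary, we may assume that $\sigma\tau_\alpha\geq0$. Pick $c\in Q_\alpha\cap\S^\sigma_{\epsilon,\xi}(\gamma_t)$, and let $\widetilde\gamma$ be the corresponding state in Definition~\ref{def:soft}. By~\eqref{eq:Lip},
$$\big|\pscal{g_\beta,\rho_{\widetilde\gamma}-\rho_{\gamma_t}}-\sigma g_\beta(c)\big|\leq C_0\,\xi\,\frac{\log s}s\qquad\text{for all }\beta .$$
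Together with~\eqref{eq:gates} and~\eqref{eq:choice}, this gives
\begin{equation}\label{eq:lower}
\tau\cdot\big(X(\widetilde\gamma)-X(\gamma_t)\big)\geq\frac{c_0}2|\tau|_\infty .
\end{equation}
On the other hand, the minimality of $\gamma_{t'}$ and of $\gamma_t$ implies
$$\E_{\mu^{t'}}(\gamma_{t'})\leq\E_{\mu^{t'}}(\widetilde\gamma),\qquad \E_{\mu^t}(\widetilde\gamma)\leq\E_{\mu^t}(\gamma_t)+\epsilon\leq\E_{\mu^t}(\gamma_{t'})+\epsilon .$$
We add these two inequalities and use~\eqref{eq:affine} to get $\tau\cdot(X(\widetilde\gamma)-X(\gamma_{t'}))\leq\epsilon$. Comparing with~\eqref{eq:lower}, we find
$$\frac{c_0}2|\tau|_\infty\leq\epsilon+\tau\cdot\big(X(\gamma_{t'})-X(\gamma_t)\big)\leq\epsilon+\frac{c_0}4|\tau|_\infty ,$$
as claimed.

\paragraph{Step 5} \textit{Conclusion.}
We cover the cube of Step 3 by at most $Cs^k$ cubes of side $c_0/(4k)$. By Step 4, the $t\in T$ for which $X(\gamma_t)$ falls in a given one of them are contained in a cube of side $4\epsilon/c_0$. Hence $|T|\leq C(\epsilon s)^k$, uniformly in $z$. Lemma~\ref{lem:slices} bounds the conditional probability of $Z$ by $C(\epsilon s)^k$. It remains to add the error $k\epsilon^k$ from Step 1.
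\end{proof}

\subsection{Counting the soft sites}

Let $\ell$ be the largest power of $2$ not exceeding $1/\epsilon$, and let $Q\subset\Lambda$ be a cube of side $\ell$. For a power of two $s\leq\ell$, we split $Q$ into dyadic cubes of side $s$. We denote by $m_s$ the largest number of these cubes met by $\S_{\epsilon,\xi}(\gamma)$, among all ground states $\gamma$.

\begin{proposition}[Number of cubes containing a soft site]\label{prop:count}
Assume {\rm(A)} and let $q\geq1$ be an integer. There exist $C_1$, $C$ and $A$ such that
$$\norm{m_s}_{L^q(\PP)}\leq C\big(1+|\log(\epsilon s)|\big)^A$$
for all $0<\epsilon\leq1/4$, $\xi\geq1$, and all powers of two $s$ with $C_1\xi|\log\epsilon|\leq s\leq\ell$.
\end{proposition}

\begin{proof}
It suffices to treat each sign separately, so we replace $\S_{\epsilon,\xi}$ by $\S^\sigma_{\epsilon,\xi}$ in the definition of $m_s$. We use Proposition~\ref{prop:k} with $k=2dq$, and we set $B=(k-1)(2D+1)^d$. Among more than $B$ dyadic cubes of the same side $s'$, one can select greedily $k$ cubes at mutual distances at least $Ds'$.

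We define increasing scales, starting from $s_0=s$. Let $\eta_i=\epsilon s_i$. If $\eta_i>4^{-d}$, we stop and set $I=i$. Otherwise, we let $\lambda_i\geq2$ be the largest power of $2$ not exceeding $\eta_i^{-1/(2d)}$, and $s_{i+1}=\lambda_is_i$. Note that $s_{i+1}\leq1/\epsilon$, hence $s_{i+1}\leq\ell$. Since $\lambda_i\geq\eta_i^{-1/(4d)}$, we have
$$|\log\eta_{i+1}|\leq\Big(1-\frac1{4d}\Big)|\log\eta_i| ,$$
and therefore
\begin{equation}\label{eq:steps}
I\leq1+4d\log\big(1+|\log(\epsilon s)|\big).
\end{equation}
At the last scale, $m_{s_I}\leq\eta_I^{-d}\leq4^{d^2}$.

For $i<I$, we call a dyadic cube of side $s_{i+1}$ \emph{crowded} if, for some ground state $\gamma$, more than $B$ of its dyadic subcubes of side $s_i$ meet $\S^\sigma_{\epsilon,\xi}(\gamma)$. There are at most $\lambda_i^{dk}$ ways to choose $k$ subcubes. By Proposition~\ref{prop:k}, a given cube is crowded with probability at most
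$$C\lambda_i^{dk}\eta_i^k\leq C\eta_i^{k/2}=C\eta_i^{dq}.$$
Clearly
$$m_{s_i}\leq B\,m_{s_{i+1}}+\lambda_i^d\,\#\{\text{crowded cubes of side }s_{i+1}\}.$$
There are $(\ell/s_{i+1})^d\leq(\lambda_i\eta_i)^{-d}$ cubes of side $s_{i+1}$. The triangle inequality in $L^q(\PP)$ thus gives
$$\norm{m_{s_i}}_{L^q(\PP)}\leq B\norm{m_{s_{i+1}}}_{L^q(\PP)}+C .$$
Hence $\norm{m_s}_{L^q(\PP)}\leq C(B+1)^I$, and we conclude by~\eqref{eq:steps}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:log}]
Let $s$ be the smallest power of $2$ such that $s\geq C_1\xi|\log\epsilon|$. The number of soft sites in $Q$ is at most $s^dm_s$ if $s\leq\ell$, and at most $s^d$ otherwise. For every $q$, Proposition~\ref{prop:count} therefore gives
\begin{equation}\label{eq:moments}
\Big\|\max_\gamma\#\big(\S_{\epsilon,\xi}(\gamma)\cap Q\big)\Big\|_{L^q(\PP)}\leq C_q\,\xi^d\,|\log\epsilon|^{A_q}.
\end{equation}
The sample can be covered by at most $(4\epsilon L)^d$ cubes of side $\ell$ contained in $\Lambda$. This proves~\eqref{eq:main}. The other statements follow from Lemma~\ref{lem:orbitals}.
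\end{proof}

\subsection{Removing the logarithm}\label{sec:sharp}

We now consider the Coulomb glass under (A) and (B). The minimizing configuration $n$ is almost surely unique. For $Q\subset\Lambda$, we set
$$N(\epsilon,Q)=\#\{j\in Q\;|\;|E_j|<\epsilon\}.$$
We denote by $N_\eta(\epsilon,Q)$ the same count, restricted to the sites where $w_j$ is $\eta$-regular. The following says that the sites with $|E_j|<\epsilon$ are a thin subset of those with $|E_j|<M\epsilon$.

\begin{lemma}[Comparison of two energy scales]\label{lem:thin}
Let $M,r\geq1$ be integers, $\eta=M\epsilon$ and $R>0$. Then
$$\EE\left(\binom{N_\eta(\epsilon,Q)}r\1_{N(\eta,Q)<R}\right)\leq\Big(\frac{2R}M\Big)^r .$$
\end{lemma}

\begin{proof}
Fix $\mu$ and a set $J\subset Q$ of $r$ sites. Let $G_J$ be the set of the $w$ such that $N(\eta,Q)<R$ and such that, for all $j\in J$, $|E_j|<\epsilon$ and $w_j$ is $\eta$-regular. For $w\in G_J$ and $\kappa\in\{0,\dots,M-1\}^J$, we define
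$$w^\kappa=w+\epsilon\sum_{j\in J}\kappa_j(1-2n_j)\,\delta_j .$$
This lowers the on-site energy of occupied sites and raises that of empty sites. Hence $n$ remains the unique minimizing configuration, $|E_j|$ increases by $\kappa_j\epsilon$ for $j\in J$, and the other site energies do not change. In particular $|E_j|<\eta$ on $J$, and $N(\eta,Q)$ is unchanged.

One recovers $n$, then $\kappa$, then $w$ from $w^\kappa$. For fixed $n$ and $\kappa$, the map $w\mapsto w^\kappa$ is a translation, which multiplies the probability density by at least $2^{-r}$. Therefore
$$(M/2)^r\,\PP(G_J)\leq\PP\big(|E_j|<\eta\text{ for all }j\in J,\ N(\eta,Q)<R\big).$$
The sum of the right side over $J$ is at most $R^r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Let $q=4d+4$ and
$$\Theta=\sup M^q\,\PP\big(N(\epsilon,Q)\geq M\big).$$
The supremum is over all real $M\geq1$, all $\epsilon\in\{1,\frac12,\frac14,\dots\}$ and all cubes $Q\subset\Lambda$ of side $1/\epsilon$. It is finite because $\Lambda$ is finite. We claim that $\Theta$ is bounded independently of $L$. This gives $\EE\,N(\epsilon,Q)\leq C$, and the theorem follows by covering $\Lambda$ as before, after replacing $\epsilon$ by the power of two in $(\epsilon,2\epsilon]$.

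Up to a factor $2^q$, we may restrict $M$ to powers of two. Let $\vartheta=1-d/b>0$ and $r=4(q+d)$. We fix $M_0\geq\max(r^2,2^{q+1})$ and a small $\epsilon_0>0$. If $M<M_0$ or $\epsilon>\epsilon_0$, then $M^q\PP(N(\epsilon,Q)\geq M)\leq C$ trivially. If $M\geq\epsilon^{-\vartheta}$, the same bound follows from~\eqref{eq:moments} with the exponent $2q$.

We are left with $\epsilon\leq\epsilon_0$ and $M_0\leq M<\epsilon^{-\vartheta}$. Let $\eta=M\epsilon\leq\epsilon^{d/b}$ and $s=1/\eta$. We split $Q$ into $M^d$ dyadic cubes $Q'$ of side $s$, and we use the notation $m_s$ with $\xi=1$. Let $N_{\rm irr}$ be the number of sites of $Q$ where $w_j$ is not $\eta$-regular. Then
$$N(\epsilon,Q)\leq N_{\rm irr}+m_s\max_{Q'}N_\eta(\epsilon,Q').$$
Consequently, $N(\epsilon,Q)\geq M$ forces one of the three events
$$N_{\rm irr}\geq M/2,\qquad m_s\geq\sqrt M/2,\qquad N_\eta(\epsilon,Q')\geq\sqrt M\ \text{ for some }Q'.$$

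By (B), $N_{\rm irr}$ is binomial with mean at most $C\epsilon^{-d}\eta^b\leq C$. The first event thus has probability at most $CM^{-q}$.

For $\epsilon_0$ small enough, we have $s\geq\epsilon^{-d/b}\geq C_1|\log\epsilon|$, and Proposition~\ref{prop:count} applies with the exponent $4q$. Since $\epsilon s=1/M$, the second event has probability at most $CM^{-2q}(1+\log M)^{4qA}\leq CM^{-q}$.

For the third event, we note that $Q'$ has side $1/\eta$, so that
$$\PP\big(N(\eta,Q')\geq M^{5/4}\big)\leq\Theta M^{-5q/4}.$$
Moreover $\binom Nr\geq(\sqrt M/r)^r$ for $N\geq\sqrt M\geq r$. Lemma~\ref{lem:thin} with $R=M^{5/4}$ then gives
$$\PP\big(N_\eta(\epsilon,Q')\geq\sqrt M,\ N(\eta,Q')<M^{5/4}\big)\leq\big(2rM^{-1/4}\big)^r=CM^{-q-d}.$$
Summing over the $M^d$ cubes $Q'$, we arrive at
$$M^q\,\PP\big(N(\epsilon,Q)\geq M\big)\leq C+\Theta M^{d-q/4}=C+\Theta/M .$$
Altogether $\Theta\leq C+2^q\Theta/M_0\leq C+\Theta/2$, which proves the claim.
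\end{proof}

\section{The Coulomb gap for a non-random background}\label{sec:onsite}

In this section $\mu$ is deterministic, for instance constant. The potential in a region can now only be shifted through the $w_j$, which is much more costly. We still obtain a gap.

\begin{theorem}[Existence of the gap]\label{thm:onsite}
Consider the Coulomb glass with a fixed $\mu\in[a,1-a]^\Lambda$. Assume that the $w_j$ are i.i.d., with a density $p$ supported in $[-W,W]$ such that $\sqrt p\in H^1(\R)$. Then, for $0<\epsilon\leq1/4$ and $L\geq1/\epsilon$,
$$\N_L(\epsilon)\leq\begin{cases}C\,\epsilon\,|\log\epsilon|^{-1/2}&\text{if }d=2,\\ C\,\epsilon^{8/7}&\text{if }d=3,\end{cases}$$
where $C$ depends only on $a$, $W$ and $p$.
\end{theorem}

We denote by $n(w)$ the minimizing configuration, which is unique for almost every $w\in\R^\Lambda$. The proof relies on the following local estimate.

\begin{lemma}[Low-energy sites and charge fluctuations]\label{lem:onsite}
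Let $B\subset\Lambda$ and $g\in[0,2]^\Lambda$ with $g\geq1$ on $B$. Let $X(w)=\pscal{g,n(w)-\mu}$, and let $\norm X_\infty$ be the essential supremum of $|X|$ on $[-W-1,W+1]^\Lambda$. Then $m=\#\{j\in B\;|\;|E_j|\leq\epsilon\}$ satisfies
$$\EE(m)\leq C\epsilon\norm g_2\Big(\EE(X^2)^{1/2}+\epsilon\norm g_2\norm X_\infty\Big)+C\epsilon^2(\#B)^2 .$$
\end{lemma}

\begin{proof}
We use that $m\leq\1_{m\geq1}+m(m-1)$.

Let $i\neq j$ and fix the other on-site energies. Given $(n_i,n_j)$, the rest of $n$ minimizes a function which does not depend on $(w_i,w_j)$, and which almost surely has a unique minimizer. Hence $(U_i,U_j)$ takes at most four values as $(w_i,w_j)$ varies. It follows that
$$\PP(|E_i|\leq\epsilon,\ |E_j|\leq\epsilon)\leq4(2\epsilon\norm p_\infty)^2,$$
and $\EE(m(m-1))\leq C\epsilon^2(\#B)^2$.

Let $t=2\epsilon$. Comparing minimizers shows that $X(w+tg)\leq X(w)\leq X(w-tg)$. Suppose that some $c\in B$ is occupied, with $|E_c|\leq\epsilon$. Using $n(w)-\delta_c$ as a trial state for $w+tg$, we get
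$$tX(w+tg)\leq t\big(X(w)-g_c\big)+\epsilon,$$
hence $X(w+tg)\leq X(w)-1/2$. If $c$ is empty, we find in the same way $X(w-tg)\geq X(w)+1/2$. Thus
$$\PP(m\geq1)\leq2\,\EE\big(X(w-tg)-X(w+tg)\big)=2\int X\,(\Psi_+^2-\Psi_-^2),$$
where $\Psi(w)=\prod_j\sqrt{p(w_j)}$ and $\Psi_\pm=\Psi(\cdot\pm tg)$. The partial derivatives of $\Psi$ are mutually orthogonal in $L^2$, so
$$\norm{\Psi_\pm-\Psi}_{L^2}\leq t\norm{g\cdot\nabla\Psi}_{L^2}\leq C\epsilon\norm g_2 .$$
The Cauchy-Schwarz inequality bounds the last integral by
$$C\epsilon\norm g_2\norm{X(\Psi_++\Psi_-)}_{L^2}\leq C\epsilon\norm g_2\big(\norm{X\Psi}_{L^2}+\epsilon\norm g_2\norm X_\infty\big).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:onsite}]
Let $1\leq s\leq L$ and $x\in[-2L,2L]^d$. We apply Lemma~\ref{lem:onsite} to $B=\{j\in\Lambda\;|\;|j-x|\leq s\}$ and then integrate over $x$. This counts each site with a weight of order $s^d$. Proposition~\ref{prop:screening} is used with $W+1$ in place of $W$.

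\medskip

We start with $d=3$. Let $\zeta\in C_c^\infty(\R^3)$ with $0\leq\zeta\leq1$ and $\zeta=1$ on $B(0,2)$. We set $\zeta_s=\zeta((\cdot-x)/s)$ and $g_j=\int\zeta_s\,\chi(\cdot-j)$. Then $\norm g_2\leq Cs^{3/2}$, and~\eqref{eq:Poisson} gives
$$|X|=\frac1{4\pi}\Big|\int_{\R^3}V\Delta\zeta_s\Big|\leq Cs .$$
We obtain $\N_L(\epsilon)\leq C(\epsilon s^{-1/2}+\epsilon^2s^3)$, and we choose $s=\epsilon^{-2/7}$.

\medskip

We now turn to $d=2$, where the same bound on $X$ would give no gain. We write the points of $\R^3$ as $(x,z)$ and take
$$g_j=\frac{4s}{\sqrt{|j-x|^2+s^2}}-\frac{4s}{\sqrt{|j-x|^2+4s^2}} .$$
This is a decreasing function of $|j-x|$, equal to $2$ at the origin and larger than $1$ at distance $s$. We have $\norm g_2\leq Cs$. By Newton's theorem,
$$X=4s\,Y_s(x),\qquad Y_s(x)=V(x,s)-V(x,2s).$$
In particular $\norm X_\infty\leq Cs$. Lemma~\ref{lem:onsite} and the Cauchy-Schwarz inequality yield
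\begin{equation}\label{eq:2d}
\N_L(\epsilon)\leq C\epsilon\left(\frac1{L^2}\,\EE\int_{[-2L,2L]^2}Y_s(x)^2\,dx\right)^{1/2}+C\epsilon^2s^2 .
\end{equation}

A bounded potential cannot oscillate on all scales. Indeed, if $u$ is bounded and harmonic in $\{z>0\}$, then
$$\int_{[-2L,2L]^2}\int_0^{4L}z\,|\nabla u|^2\,dz\,dx\leq CL^2\norm u_\infty^2$$
by the Carleson measure estimate~\cite{FS}. We apply this to $u(x,z)=V(x,z+1/2)$. Since $Y_s(x)^2\leq\int_s^{2s}z|\partial_zV(x,z)|^2dz$, we get
$$\sum_{s\in\{1,2,4,\dots\},\ s\leq L}\ \frac1{L^2}\int_{[-2L,2L]^2}Y_s(x)^2\,dx\leq C .$$
There is therefore a power of two $s\leq\epsilon^{-1/4}$ for which the parenthesis in~\eqref{eq:2d} is at most $C/|\log\epsilon|$. This concludes the proof.
\end{proof}

\section{Thermodynamic limit}\label{sec:thermo}

We finally pass to the infinite Coulomb glass by averaging over translations, as in~\cite[Section 5]{CLL}. We assume that the pairs $(\mu_j,w_j)_{j\in\Z^d}$ are i.i.d., with values in $[a,1-a]\times[-W,W]$.

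For each $L$, we choose measurably a minimizing configuration $n$ in $\Lambda$, extend it by zero, and let $V$ be its potential. We translate $(\mu,w,n,V)$ by a vector chosen uniformly in $\Lambda$, independently of the disorder, so that this site becomes the origin. We call $\PP_L$ the resulting law.

\begin{corollary}[Stationary ground states have a Coulomb gap]
The sequence $(\PP_L)$ has weak limit points. Under any of them, $(\mu,w,n,V)$ is $\Z^d$-stationary, $(\mu,w)$ has its original law, and $V$ is a bounded solution of
$$-\Delta V=4\pi\sum_{j\in\Z^d}(n_j-\mu_j)\,\chi(\cdot-j).$$
With $E_j=w_j+V(j)-3(n_j-\mu_j)$, the quantity~\eqref{eq:flip} is almost surely non-negative for every finite set $B\subset\Z^d$. The number of states per unit volume
$$\N(\epsilon)=\PP(|E_0|<\epsilon)$$
satisfies the bound of Theorem~\ref{thm:log}, \ref{thm:sharp} or~\ref{thm:onsite}, under the corresponding assumptions.
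\end{corollary}

\begin{proof}
By Proposition~\ref{prop:screening} and the bound $|\Delta V|\leq24$, the potentials are uniformly bounded and uniformly Lipschitz. The laws $\PP_L$ thus live on a fixed compact metric space, for the topology of local uniform convergence. A given translation changes $\PP_L$ by $O(1/L)$ in total variation, so the limits are stationary.

Any fixed finite set of sites lies in the translated sample with probability tending to one. Poisson's equation, tested against a compactly supported function, and the non-negativity of~\eqref{eq:flip} for a given $B$ are closed local conditions. They therefore pass to the limit. Lastly, $E_0$ is a continuous function of $(\mu,w,n,V)$, hence $\PP(|E_0|<\epsilon)\leq\limsup_{L\to\infty}\N_L(\epsilon)$.
\end{proof}

In the terminology of~\cite{CLL}, $\gamma={\rm diag}(n)$ is a stationary density matrix, and $\N(\epsilon)$ is the trace per unit volume of the spectral projection $\1_{(-\epsilon,\epsilon)}(H)$ of its mean-field operator.

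\addcontentsline{toc}{section}{Appendix: Proof of Lemma~\ref{lem:slices}}
\section*{Appendix: Proof of Lemma~\ref{lem:slices}}

Let $\Psi_\alpha(y)=\prod_{j\in F_\alpha}\psi(y_j)$, so that the density of $y$ is $\prod_\alpha\Psi_\alpha^2$. We set
$$G_\alpha=\Psi_\alpha^2+\big|f_\alpha\cdot\nabla(\Psi_\alpha^2)\big| .$$
Since $\int\psi\psi'=0$, the partial derivatives of $\Psi_\alpha$ are mutually orthogonal in $L^2(\R^{F_\alpha})$. Hence
$$\int_{\R^{F_\alpha}}G_\alpha\leq1+2\norm{f_\alpha\cdot\nabla\Psi_\alpha}_{L^2}\leq1+2\norm{\psi'}_{L^2}.$$
The elementary inequality $\varphi(0)\leq\int_0^1(|\varphi|+|\varphi'|)$ gives
$$\Psi_\alpha(y)^2\leq\int_0^1G_\alpha(y-t_\alpha f_\alpha)\,dt_\alpha .$$
We multiply these inequalities, integrate over $Z$, and change variables to $z=y-\sum_\alpha t_\alpha f_\alpha$. As the sets $F_\alpha$ are disjoint, we obtain
$$\PP(y\in Z)\leq\int_{\R^F}\prod_\alpha G_\alpha(z)\ \Big|\Big\{t\in[0,1]^k\;\Big|\;z+\sum_\alpha t_\alpha f_\alpha\in Z\Big\}\Big|\,dz\leq\big(1+2\norm{\psi'}_{L^2}\big)^k\eta .\qed$$

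\begin{thebibliography}{99}

\bibitem{AW} M. Aizenman, J. Wehr, Rounding effects of quenched randomness on first-order phase transitions, Comm. Math. Phys. 130 (1990) 489--528.

\bibitem{BLLS} V. Bach, E.H. Lieb, M. Loss, J.P. Solovej, There are no unfilled shells in unrestricted Hartree-Fock theory, Phys. Rev. Lett. 72 (1994) 2981--2983.

\bibitem{BLBL} X. Blanc, C. Le Bris, P.-L. Lions, The energy of some microscopic stochastic lattices, Arch. Ration. Mech. Anal. 184 (2007) 303--339.

\bibitem{CLL} \'E. Canc\`es, S. Lahbabi, M. Lewin, Mean-field models for disordered crystals, J. Math. Pures Appl. 100 (2013) 241--274.

\bibitem{CohenHernandez} A. Cohen, F. Hern\'andez, A simple bound on fluctuations in the 3D Coulomb gas, arXiv:2510.27129.

\bibitem{DLR} J.H. Davies, P.A. Lee, T.M. Rice, Properties of the electron glass, Phys. Rev. B 29 (1984) 4260.

\bibitem{Ducatez} R. Ducatez, Anderson localisation for infinitely many interacting particles in Hartree-Fock theory, J. Spectr. Theory 8 (2018) 1019--1050.

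\bibitem{Efros} A.L. Efros, Coulomb gap in disordered systems, J. Phys. C 9 (1976) 2021.

\bibitem{ES} A.L. Efros, B.I. Shklovskii, Coulomb gap and low temperature conductivity of disordered systems, J. Phys. C 8 (1975) L49.

\bibitem{EfrosSkinner} A.L. Efros, B. Skinner, B.I. Shklovskii, Coulomb gap in the one-particle density of states in three-dimensional systems with localized electrons, Phys. Rev. B 84 (2011) 064204.

\bibitem{Epperlein} F. Epperlein, M. Schreiber, T. Vojta, Quantum Coulomb glass within a Hartree-Fock approximation, Phys. Rev. B 56 (1997) 5890.

\bibitem{FS} C. Fefferman, E.M. Stein, $H^p$ spaces of several variables, Acta Math. 129 (1972) 137--193.

\bibitem{Lieb} E.H. Lieb, Variational principle for many-fermion systems, Phys. Rev. Lett. 46 (1981) 457--459.

\bibitem{LS} E.H. Lieb, R. Seiringer, The Stability of Matter in Quantum Mechanics, Cambridge University Press, 2010.

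\bibitem{MasseyLee} J.G. Massey, M. Lee, Direct observation of the Coulomb correlation gap in a nonmetallic semiconductor, Si:B, Phys. Rev. Lett. 75 (1995) 4266.

\bibitem{MatosSchenker} R. Matos, J. Schenker, Localization and IDS regularity in the disordered Hubbard model within Hartree-Fock theory, Comm. Math. Phys. 382 (2021) 1725--1768.

\bibitem{Minami} N. Minami, Local fluctuation of the spectrum of a multidimensional Anderson tight binding model, Comm. Math. Phys. 177 (1996) 709--725.

\bibitem{Mobius} A. M\"obius, M. Richter, B. Drittler, Coulomb gap in two- and three-dimensional systems: simulation results for large samples, Phys. Rev. B 45 (1992) 11568.

\bibitem{MullerWyart} M. M\"uller, M. Wyart, Marginal stability in structural, spin, and electron glasses, Annu. Rev. Condens. Matter Phys. 6 (2015) 177--200.

\bibitem{MVV} K. Mulmuley, U.V. Vazirani, V.V. Vazirani, Matching is as easy as matrix inversion, Combinatorica 7 (1987) 105--113.

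\bibitem{Pollak} M. Pollak, Effect of carrier-carrier interactions on some transport properties in disordered semiconductors, Discuss. Faraday Soc. 50 (1970) 13.

\bibitem{Srinivasan} G. Srinivasan, Statistical mechanics of charged traps in an amorphous semiconductor, Phys. Rev. B 4 (1971) 2581.

\bibitem{Thoma} E. Thoma, A maximum principle for the Coulomb gas: microscopic density bounds, confinement estimates, and high temperature limits, arXiv:2501.02733.

\bibitem{Wegner} F. Wegner, Bounds on the density of states in disordered systems, Z. Phys. B 44 (1981) 9--15.

\bibitem{YangMacDonald} S.-R.E. Yang, A.H. MacDonald, Coulomb gaps in a strong magnetic field, Phys. Rev. Lett. 70 (1993) 4110.

\end{thebibliography}

\end{document}
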